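\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\sz}{\mathsf{z}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\si}{\sigma}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\Re}{\operatorname{Re}}
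\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Gromov-Witten invariants along a ray]{On the growth of Gromov-Witten invariants of toric Calabi-Yau 3-folds along a ray of curve classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14N35, Secondary 14J33, 14P25}

\begin{abstract}
Let $X$ be a smooth semi-projective toric Calabi-Yau 3-fold of Picard rank $r$. Let $\beta$ be a curve class in the interior of the dual of the movable cone, with nonzero degree on each compact toric divisor and positive degree on each non-compact one. We determine the asymptotics of the individual Gromov-Witten invariants $N_{g,k\beta}$ as $k\to\infty$, in every genus. If $\beta$ is negative on exactly $n$ toric divisors, then $|N_{g,k\beta}|$ is asymptotic to a constant times $e^{kS}k^{2g-2-(r+n)/2}(\log k)^{2g-2n}$. The rate $S$ is the value of a Monge-Amp\`ere extremal problem. The constant is a sum over spanning trees on the $n$ nodes of a Harnack curve. The power of the logarithm is the one predicted by Bershadsky-Cecotti-Ooguri-Vafa for one-parameter models only when $n=1$.
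\end{abstract}

\maketitle

{\small \tableofcontents}

\section{Introduction}

\subsection{Background and motivation}
The genus $g$ Gromov-Witten (GW) invariants $N_{g,\beta}$ of a Calabi-Yau 3-fold are the coefficients of a power series $F_g$. Mirror symmetry identifies $F_g$ with an analytic function on a moduli space of complex structures. The growth of the invariants should therefore be governed by degenerations of the mirror.

\subsubsection{Models with one K\"ahler parameter}
Candelas, de la Ossa, Green and Parkes \cite{CdGP} used the conifold degeneration to estimate the genus zero invariants of the quintic. Bershadsky-Cecotti-Ooguri-Vafa (BCOV) \cite{BCOV} predicted that in every genus
\begin{equation}\label{eqn:BCOV}
N_{g,d}\sim C_g\, e^{dt_c}\, d^{2g-3}(\log d)^{2g-2},\qquad d\to\infty,
\end{equation}
where $t_c$ is the K\"ahler parameter of the conifold point. Klemm-Zaslow \cite{KZ} carried this analysis over to local $\bP^2$ and other one-parameter local models, and Doran-Kerr \cite{DK} studied the genus zero rate through algebraic $K$-theory. See \cite{CSV,AKP} for numerical work. The local input to \eqref{eqn:BCOV} is the polar behavior of $F_g$ at a conifold point. For toric mirror curves acquiring one node, the full conifold gap is now a theorem of Chen-Chen-Fang-Zong \cite{CCFZ}. All genus asymptotics for $\bP^2$ itself were obtained by Guo-Tian-Xu \cite{GTX}.

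\subsubsection{Models with several K\"ahler parameters}
In higher Picard rank one can restrict $F_g$ to a line, but this adds up the invariants of many classes. Much less is known about a single large class. Konishi-Sakai \cite{KS} considered fibered geometries with the base degree fixed, where the growth is polynomial. Exponential growth along rays $\{k\beta\}$ is seen in computations, and such rays play a role in the reconstruction of K\"ahler moduli spaces in \cite{GHMMR}. We are not aware of a published asymptotic formula for $N_{g,k\beta}$ on a toric 3-fold with several compact divisors, even a conjectural one. In this paper we prove such a formula.

\subsection{Statement of the main result and outline of the proof}
Let $X$ be the toric Calabi-Yau 3-fold given by a regular unimodular triangulation of a lattice polygon $\Delta$. Its toric divisors $D_m$ are indexed by $\cA=\Delta\cap\bZ^2$, and its Picard rank is $r=|\cA|-3$. For a curve class $\beta$ put $\beta_m=D_m\cdot\beta$. We call $\beta$ \emph{admissible} if it lies in the interior of the dual of the movable cone, no $\beta_m$ vanishes, and $\beta_m>0$ for $m\in\partial\Delta$ (Definition \ref{def:adm}). Set
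$$
J=\{j\in\cA:\beta_j<0\},\qquad n=|J|,\qquad d_j=-\beta_j,\qquad
\epsilon(\beta)=(-1)^{\sum_m\beta_m m_1m_2}.
$$
Let $\cS$ be the set of continuous convex functions $\si$ on $\Delta$ with $\det D^2\si\geq\pi^2$ almost everywhere. Define $S(\beta)$ and positive numbers $b_g(\beta)$ by
\begin{equation}\label{eqn:S}
S(\beta)=\min_{\si\in\cS}\sum_{m\in\cA}\beta_m\si(m),\qquad
\sum_{g\geq0}b_g(\beta)w^{2g}=\prod_{j\in J}\Big(\frac{d_jw/4\pi}{\sin(d_jw/4\pi)}\Big)^2.
\end{equation}

\medskip
\noindent{\bf Theorem \ref{thm:main} (all genus asymptotics along a ray).}
{\it Let $\beta$ be admissible and $g\geq 0$. As $k\to\infty$,
\begin{multline}\label{eqn:main}
N_{g,k\beta}=(-1)^{g-1}\epsilon(\beta)^k\, b_g(\beta)\,C(\beta)\\
\cdot e^{kS(\beta)}\,k^{2g-2-\frac{r+n}{2}}\,(\log k)^{2g-2n}
\Big(1+O\Big(\frac{\log\log k}{\log k}\Big)\Big),
\end{multline}
where $S(\beta)>0$ and
\begin{equation}\label{eqn:C}
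C(\beta)=\frac{4\pi^2\,\iota\,\cT}{\sqrt{\det(2\pi\Psi'')}\ \prod_{j\in J}d_j^3}>0,\qquad
\cT=\sum_{\substack{\text{trees with}\\ \text{vertex set }J}}\ \prod_{\text{edges }jl}2d_jd_l\,G(p_j,p_l).
\end{equation}}

The data in \eqref{eqn:C} are defined in Section \ref{sec:saddle}. The minimum in \eqref{eqn:S} is realized by a Harnack curve with nodes $p_j$, $j\in J$, and $G$ is the Green function of one half of its normalization. The matrix $\Psi''$ is the Hessian of the functional in \eqref{eqn:S} along the Harnack curves with these nodes. It is computed with the values at three vertices of $\Delta$ held fixed, and $\iota$ is twice the area of the triangle on these vertices. The same formula holds for Gopakumar-Vafa invariants (Corollary \ref{cor:GV}).

The proof writes $N_{g,k\beta}$ as a Fourier coefficient of a B-model amplitude, by the Remodeling Theorem \cite{BKMP,EO15,FLZ}. We then move the torus of integration from the large radius limit to the Harnack curve. The global step is to show that the inverse mirror map is holomorphic along the way. This follows from the comparison principle for the real Monge-Amp\`ere equation: among curves with given absolute values of the K\"ahler parameters, the Harnack curve has the smallest holes in its amoeba.

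The local step takes place where $n$ conifold divisors meet. There we identify the leading part of the Eynard-Orantin graph sum with the Wick expansion of a heat flow on $\bC^n$, run for a time of order $1/\log k$. Its initial condition consists of $n$ copies of the Gaussian free energy, coupled by $G$. A graph contributes to the Fourier coefficient only if it is singular in all $n$ variables. The smallest such graphs are trees.

\subsection{Some remarks}
\begin{itemize}
\item For $n\geq2$ the most singular terms of $F_g$ do not give the answer, because each of them involves a single node. The leading term of \eqref{eqn:main} comes from a correction of relative size $(\log k)^{2-2n}$.
\item If $X$ resolves an isolated singularity, the condition $\beta_m>0$ on $\partial\Delta$ is automatic. The theorem then covers the whole interior of the dual of the movable cone, apart from one hyperplane for each compact divisor.
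\item The relation between Ronkin functions and periods is due to Passare-Rullg{\aa}rd \cite{PR}. Kenyon-Okounkov \cite{KO} introduced intercepts and areas of holes as coordinates on Harnack curves, and Ooguri-Yamazaki \cite{OY} connected Ronkin functions with topological strings. Curves with the maximal number of nodes appear in \cite{CGM} as maximal conifold points. Our extraction of coefficients follows the methods of \cite{FO,PW}.
\end{itemize}

\subsection{Future work}
We do not treat classes with some $\beta_m=0$, or classes which are negative on a non-compact divisor. The exponents in \eqref{eqn:main} jump across the hyperplanes $\beta_m=0$, and it would be interesting to have a formula which is uniform near them.

\subsection{Overview of the paper}
Section \ref{sec:A} fixes the A-model notation. Section \ref{sec:curve} constructs the Harnack curve attached to $\beta$. Section \ref{sec:map} continues the inverse mirror map. Section \ref{sec:B} describes the B-model amplitudes near a curve with several nodes. Section \ref{sec:asym} proves the main theorem and gives two examples.

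\subsection{List of notations}
\begin{center}
\begin{tabular}{|c|l|}
\hline
$\cK$ & open cone of strictly convex functions on $\cA$\\ \hline
$\Omega$ & interior of $\Delta$ with the lattice points removed\\ \hline
$R_P$, $\si_P$ & Ronkin function of $P$ and its Legendre transform\\ \hline
$E_m$ & hole of order $m$ in the amoeba\\ \hline
$t=\mu(P)$ & K\"ahler parameters and the mirror map\\ \hline
$t'$, $s_j$ & $(t_m)_{m\notin J}$ and the vanishing periods\\ \hline
$\Sigma$, $\fh_m$, $G$ & half of a Harnack curve, harmonic measures, Green function\\ \hline
$W_g$ & a third derivative of the genus $g$ potential\\ \hline
\end{tabular}
\end{center}

\section{A-model Geometry and Invariants}\label{sec:A}

\subsection{Curve classes and the movable cone}
We assume that $\Delta$ has an interior lattice point. The divisor $D_m$ is compact exactly when $m$ is interior. The map $\beta\mapsto(\beta_m)$ identifies $H_2(X;\bZ)$ with
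$$
\bL=\Big\{\beta\in\bZ^{\cA}:\sum_m\beta_m=0,\ \sum_m\beta_m m=0\Big\}.
$$
For a function $\tau$ on $\cA$ or $\Delta$ we write $\beta\cdot\tau=\sum\beta_m\tau(m)$. This vanishes when $\tau$ is affine.

Let $\cK\subset\bR^{\cA}$ be the open convex cone of those $\tau$ for which every point $(m,\tau_m)$ is a vertex of the lower convex hull. Modulo affine functions, its closure is the movable cone. Finitely many rational walls cut $\cK$ into the K\"ahler cones of the regular unimodular triangulations of $\Delta$ \cite[Chapter 7]{GKZ}. Crossing a wall is the flop of a $(-1,-1)$-curve.

\begin{definition}\label{def:adm}
A class $\beta\in\bL$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] $\beta\cdot\tau>0$ for every $\tau\in\overline{\cK}$ which is not affine;
\item[(ii)] $\beta_m\neq0$ for all $m\in\cA$, and $\beta_m>0$ for $m\in\partial\Delta$.
\end{enumerate}
\end{definition}

\subsection{Gromov-Witten invariants and flops}
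The invariants $N_{g,\gamma}\in\bQ$, $\gamma\in\bL\setminus\{0\}$, are defined by localization with respect to the Calabi-Yau torus \cite{LLLZ}. They are the usual invariants when the moduli space is compact.

\begin{theorem}[Konishi-Minabe \cite{KM}]\label{thm:flop}
The invariant $N_{g,\gamma}$ is unchanged by the flop of a toric $(-1,-1)$-curve whose class is not proportional to $\gamma$.
\end{theorem}

The class of a flopped curve changes sign on $\cK$. So for admissible $\beta$, the numbers $N_{g,k\beta}$ do not depend on the triangulation.

\section{Geometry of the Mirror Curve}\label{sec:curve}

\subsection{Amoebas and the Monge-Amp\`ere inequality}
Let $P=\sum_{m\in\cA}a_mx^{m_1}y^{m_2}$ have Newton polygon $\Delta$. Let $C_P$ be its zero set in $T=(\bC^*)^2$, and let $\overline{C}_P$ be the closure in the toric surface of $\Delta$. We call $cP(ax,by)$, with $|a|=|b|=|c|=1$, a \emph{rotation} of $P$. Put $\Log(x,y)=(\log|x|,\log|y|)$. The \emph{amoeba} is $\Log C_P$.

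The Ronkin function $R_P(u)$ is the mean of $\log|P|$ over $\Log^{-1}(u)$. Its Legendre transform is $\si_P(\xi)=\sup_u(\xi\cdot u-R_P(u))$. We recall some standard facts \cite{PR,Bo}.
\begin{itemize}
\item The function $\si_P$ is continuous and convex on $\Delta$, and depends continuously on $P$ in the uniform norm. At a vertex it equals $-\log|a_m|$. It is affine between consecutive lattice points of an edge, and its slopes there are the logarithms of the absolute values of the roots of the edge polynomial.
\item Let $E_m$ be the interior of the subdifferential $\partial\si_P(m)$. We call it the \emph{hole} of order $m\in\cA$. The non-empty holes are the components of the complement of the amoeba.
\item Mahler's inequality $|a_m|e^{m\cdot u}=O(e^{R_P(u)})$ holds with a constant depending only on $\Delta$.
\end{itemize}

Write $\MA(\si)(E)=|\partial\si(E)|$ for the Monge-Amp\`ere measure of a convex function. We identify constants with multiples of Lebesgue measure. Thus $\cS$ is defined by $\MA(\si)\geq\pi^2$. It is convex by Minkowski's determinant inequality. We use the \emph{comparison principle} \cite[Chapter 2]{Fi}: if two convex functions are continuous on the closure of a bounded open set, with $\MA(\si_1)\leq\MA(\si_2)$ inside and $\si_1\geq\si_2$ on the boundary, then $\si_1\geq\si_2$ inside.

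\begin{lemma}\label{lm:MA}
We have $\MA(\si_P)\leq\pi^2$ on $\Omega=\operatorname{Int}\Delta\setminus\cA$. Equality holds if and only if a rotation of $P$ defines a possibly singular Harnack curve.
\end{lemma}
\begin{proof}
On the amoeba $\MA(R_P)\geq\pi^{-2}$ \cite[Corollary 1]{MR}. For a Borel set $E\subset\Delta$, almost every point of $\partial\si_P(E)$ is mapped into $E$ by $\nabla R_P$. Hence the part of $\partial\si_P(E)$ in the amoeba has area at most $\pi^2|E|$. If $E\subset\Omega$, this part is all of $\partial\si_P(E)$, which gives the inequality. Taking $E=\Delta\setminus\Omega$ shows that the amoeba has area $\MA(\si_P)(\Omega)$. The case of equality is then \cite[Theorem 1]{MR}.
\end{proof}

\begin{lemma}\label{lm:compare}
If $\si\in\cS$ and $\si_P=\si$ on $\cA$, then $\si_P\geq\si$ on $\Delta$. In particular, $\partial\si_P(m)\supset\partial\si(m)$ for all $m\in\cA$.
\end{lemma}
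\begin{proof}
On $\partial\Delta$ the function $\si_P$ interpolates the lattice values of $\si$ linearly, so $\si_P\geq\si$ on $\partial\Omega$. Apply Lemma \ref{lm:MA} and the comparison principle.
\end{proof}

\subsection{Periods}
Put $\epsilon_m=(-1)^{m_1m_2}$. If $E_m\neq\emptyset$, let $T_m=\Log^{-1}(u)$ for some $u\in E_m$. The function $x^{-m_1}y^{-m_2}P$ has a continuous logarithm on $T_m$. Define
\begin{equation}\label{eqn:t}
t_m(P)=\frac{-1}{(2\pi\ii)^2}\int_{T_m}\log(\epsilon_mx^{-m_1}y^{-m_2}P)\,\frac{dx}{x}\wedge\frac{dy}{y}\ \in\ \bC/2\pi\ii\bZ.
\end{equation}
This is holomorphic in $P$, and $\Re t_m=\si_P(m)$. Let $\cU\subset\bC^{\cA}$ be the open set where all holes are non-empty. The \emph{mirror map} is $\mu=(t_m)_{m\in\cA}$, defined on $\cU$. For $P\in\cU$ the roots of each edge polynomial have distinct absolute values, so $\overline{C}_P$ is transverse to the toric boundary.

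Suppose that $C_P$ is smooth. The tube map identifies $H_1(C_P)$ with the kernel of $H_2(T\setminus C_P)\to H_2(T)$. So $T_m-T_{m'}$ is the tube over a unique class $\alpha_{mm'}$. It is represented by the part of $C_P$ over a generic path from $E_m$ to $E_{m'}$. For a tangent vector $\dot P$, the residue formula gives
\begin{equation}\label{eqn:period}
\dot t_m-\dot t_{m'}=\frac{\pm1}{2\pi\ii}\int_{\alpha_{mm'}}\varpi,\qquad
\varpi=\Res_{C_P}\Big(\frac{\dot P}{P}\,\frac{dx}{x}\wedge\frac{dy}{y}\Big).
\end{equation}

\subsection{Harnack curves}
A Harnack curve is \emph{transverse} if $E_m\neq\emptyset$ for all $m\in\partial\Delta$. Such curves exist, and they have the following properties \cite{Mi,MR,KO,Ol}.
\begin{enumerate}
\item[(H1)] The curve is irreducible. Each non-empty hole $E_m$ is bounded by the image of a component $\Gamma_m$ of the real locus. Let $J$ be the set of $j$ with $E_j=\emptyset$. There is one isolated real node $p_j$ for each $j\in J$, and there are no other singularities. A small real deformation which turns all nodes into ovals is Harnack.
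\item[(H2)] The real locus cuts the normalization into two planar halves. Fix one half $\Sigma$ and regard $p_j$ as a point of it. Then $\Log$ is a diffeomorphism from $\Sigma$ to the interior of the amoeba, and on $\Sigma$
\begin{equation}\label{eqn:grad}
\nabla R_P\circ\Log=\pm\pi^{-1}(\arg y,-\arg x)+\text{constant}.
\end{equation}
This map is a diffeomorphism $\Sigma\to\Omega\cup J$. It sends $p_j$ to $j$ and tends to $m$ along $\Gamma_m$.
\item[(H3)] Up to changes of the signs of $P,x,y$, the smooth transverse Harnack curves form a connected family, which contains the curves patchworked with the signs $\epsilon_m$.
\end{enumerate}
By (H3) we can choose the signs so that all $t_m$ are real. A \emph{Harnack polynomial} is such a polynomial or a limit of them with Newton polygon $\Delta$.

In the transverse case, (H2) shows that $\si_P$ is a real analytic solution of $\det D^2\si_P=\pi^2$ on $\Omega\cup J$. Each $m\in\cA$ has a supporting affine function which touches $\si_P$ only at $m$, so $\si_P|_{\cA}\in\cK$. Let $\fh_m$ be the harmonic measure of $\Gamma_m$ in $\Sigma$. Let $G(p,p')>0$ be the Dirichlet Green function of $\Sigma$, with singularity $-\log|p-p'|$.

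\subsection{Deformations of a nodal Harnack curve}
Let $P^*$ be a transverse Harnack polynomial with nodes indexed by $J$. The functions $t'=(t_m)_{m\notin J}$ are holomorphic near $P^*$. Let $\nu_j$ be the vanishing cycle at $p_j$, and put
$$
s_j=\frac{1}{4\pi^2}\oint_{\nu_j}\log x\ d\log y .
$$
We orient $\nu_j$ so that $4\pi^2s_j$ is the area of $E_j$ when the node opens into an oval. Then $s_j$ is holomorphic near $P^*$, it vanishes exactly when the node persists, and $\dot s_j=\pm(2\pi)^{-2}\int_{\nu_j}\varpi$.

\begin{lemma}\label{lm:local}
\begin{enumerate}
\item[(a)] The functions $(t',s)$ are coordinates near $P^*$. Real points with all $s_j\geq0$ are Harnack polynomials.
\item[(b)] There are holomorphic functions $\varphi_j(t',s)$ such that at these points
\begin{equation}\label{eqn:tj}
t_j:=\si_P(j)=\varphi_j(t',s)+s_j\log s_j,\qquad j\in J.
\end{equation}
\item[(c)] At $P^*$ we have $\partial\varphi_j/\partial t_m=\fh_m(p_j)$, and $\partial\varphi_j/\partial s_l=-2G(p_j,p_l)$ for $l\neq j$.
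\item[(d)] The Hessian of $\varphi_j(\,\cdot\,,0)$ at $P^*$ is negative definite modulo affine functions.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P$ be a Harnack polynomial near $P^*$ and let $\dot P$ be real. The form $\varpi$ is real along the real locus and has at most simple poles at the punctures and nodes. So $\pm\pi^{-1}\Im\varpi=dU$ for a harmonic function $U$ on $\Sigma$ minus the nodes. It is bounded near the punctures and constant on each $\Gamma_m$. The cycle $\alpha_{mm'}$ is the double of a path in $\Sigma$. By \eqref{eqn:period}, we may therefore fix the sign and the constant so that $U=\dot t_m$ on $\Gamma_m$. The flux of $U$ around $p_j$, or around $\Gamma_j$ if the node has opened, is $\pm4\pi\dot s_j$.

(a) Suppose that $\dot t'=0$ and $\dot s=0$ at $P^*$. Then $U=0$ by the maximum principle. So $\varpi=0$ and $\dot P$ is a multiple of $P^*$. This multiple is zero since $\dot t'=0$. The second statement follows from (H1).

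(b) Fix a vertex $m_0$ of $\Delta$. The cycle $\alpha_{jm_0}$ meets $\nu_j$ once and misses the other $\nu_l$. By \eqref{eqn:period} and the Picard-Lefschetz formula, $dt_j\mp d(s_j\log s_j)$ continues to a single-valued form on $\{\prod s_l\neq0\}$. It has logarithmic growth, so it is holomorphic near $P^*$. It is also closed, which gives \eqref{eqn:tj} up to the sign of the last term. Opening only the node $p_j$, with $t'$ fixed, adds an atom to $\MA(\si_P)$ at $j$. By comparison this does not raise $\si_P(j)$, and the sign follows.

(c) At $P^*$ the boundary values and fluxes give
$$
U=\sum_{m\notin J}\dot t_m\fh_m-2\sum_{l\in J}\dot s_l\,G(\,\cdot\,,p_l).
$$
The sign of the second sum is fixed by (b), since the value of $U$ on a small oval $\Gamma_l$ is $\dot s_l\log s_l+O(1)$. If $\dot s_j=0$, then $\varpi$ has no period on the neck at $p_j$. In that case $\dot t_j=U|_{\Gamma_j}$ tends to $U(p_j)$ as $P\to P^*$.

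(d) Let $v$ be real, and let $\si_a$ be the function $\si_P$ at $t'=t'(P^*)+av$, $s=0$. By \eqref{eqn:grad} it is real analytic on $\Omega\cup J$, jointly with $a$. Comparison on $\Omega\cup J$ gives $\si_0\geq\frac12(\si_a+\si_{-a})$, so $\ddot\si\leq0$. Let $\mathcal L$ be the linearization of $\det D^2$ at $\si_0$, an elliptic operator. Differentiating the equation gives
$$
\mathcal L\dot\si=0,\qquad \mathcal L\ddot\si=-2\det D^2\dot\si .
$$
By the first identity $\det D^2\dot\si\leq0$, with equality only where $D^2\dot\si=0$. If $\ddot\si(j)=0$, the strong maximum principle gives $\ddot\si\equiv0$, so $\dot\si$ is affine. Differentiating \eqref{eqn:grad} shows that the pullback of $\dot\si$ to $\Sigma$ is $\pm U$ plus a constant. Taking boundary values, we see that $v_m$ is an affine function of $m$.
\end{proof}

\subsection{The Harnack curve of a curve class}\label{sec:saddle}

\begin{proposition}\label{prop:saddle}
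Let $\beta$ be admissible. There is a transverse Harnack polynomial $P^*$ whose nodes are indexed by $J=\{j:\beta_j<0\}$ and which satisfies
\begin{equation}\label{eqn:balance}
\beta_m=\sum_{j\in J}d_j\,\fh_m(p_j),\qquad m\notin J.
\end{equation}
The function $\si^*=\si_{P^*}$ attains the minimum in \eqref{eqn:S}, and $S(\beta)>0$. These conditions determine $\si^*$ up to an affine function.
\end{proposition}
\begin{proof}
Let $m\in\partial\Delta$ be a lattice point which is not a vertex, with neighbors $m^\pm$ on its edge. Put $w_m=\si_P(m^+)+\si_P(m^-)-2\si_P(m)$. We claim that on a transverse Harnack curve
\begin{equation}\label{eqn:width}
\fh_m(p_j)\leq w_m\quad\text{for every node }p_j.
\end{equation}
Choose lattice coordinates in which the edge lies on $\xi_2=0$ and $\Delta$ lies above it. By \eqref{eqn:grad}, a branch of $\pm\log x$ plus a constant has imaginary part $\pi\xi_2$. It maps $\Sigma$ into the upper half plane, $\Gamma_m$ into a real interval of length $w_m$, and $p_j$ to height at least $\pi$. By the maximum principle, $\fh_m(p_j)$ is at most the harmonic measure of the concentric interval of length $2w_m$. This is at most $2w_m/\pi^2$, which proves the claim.

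Fix $0<w<1/\sum_jd_j$ so small that some Harnack polynomial has all $w_m\geq w$. Minimize $\beta\cdot\si_P$ over all such polynomials, normalized so that $\si_P$ vanishes at three vertices. Along a minimizing sequence $\si_P|_{\cA}$ is bounded, by Definition \ref{def:adm}(i). By convexity $\si_P$ is bounded on $\Delta$. So the coefficients are bounded, and those at the vertices stay away from zero. Hence there is a minimizer $P^*$, and it is transverse. Let $J^*$ index its nodes.

If $j\in J^*$ had $\beta_j>0$, then by \eqref{eqn:tj} a small $s_j>0$ would decrease $\beta\cdot\si_P$. Hence $J^*\subset J$. Now vary $t'$ with $s=0$. The constraints are linear in $t'$, so Lemma \ref{lm:local}(c) gives
$$
\beta_m-\sum_{j\in J^*}d_j\fh_m(p_j)=\sum_{m'}\lambda_{m'}\frac{\partial w_{m'}}{\partial t_m},\qquad m\notin J^*,
$$
with multipliers $\lambda_{m'}\geq0$ which vanish unless $w_{m'}=w$. Suppose that the largest multiplier $\lambda_m$ is positive. The right side at this $m$ is $\lambda_{m^+}+\lambda_{m^-}-2\lambda_m\leq0$, where $\lambda=0$ at vertices. Then \eqref{eqn:width} gives $\beta_m<1$, contrary to Definition \ref{def:adm}(ii). So all multipliers vanish. It follows that $\beta_m\geq0$ for $m\notin J^*$. Therefore $J^*=J$, and \eqref{eqn:balance} holds.

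Define
\begin{equation}\label{eqn:Psi}
\Psi(t')=\sum_{m\notin J}\beta_mt_m-\sum_{j\in J}d_j\varphi_j(t',0).
\end{equation}
By \eqref{eqn:balance} and Lemma \ref{lm:local}, $\Psi$ is critical at $P^*$, with Hessian positive definite modulo affine functions. Given $\si\in\cS$, take $v=(\si-\si^*)|_{\cA\setminus J}$ and define $\si_a$ as in the proof of Lemma \ref{lm:local}(d). For small $a>0$, comparison gives $\si_a\geq(1-a)\si^*+a\si$, with equality on $\cA\setminus J$. Hence
$$
\Psi(t'(P^*)+av)=\beta\cdot\si_a\leq(1-a)\,\beta\cdot\si^*+a\,\beta\cdot\si .
$$
So $\beta\cdot\si\geq\beta\cdot\si^*$, and equality forces $v$ to be affine. By comparison, $\si^*$ is determined by its values on $\cA\setminus J$, and uniqueness follows. Finally $S(\beta)>0$ because $\si^*|_{\cA}\in\cK$.
\end{proof}

From now on $\beta$ and $P^*$ are fixed. We write $S=S(\beta)$ and $\tau^*=\si^*|_{\cA}$. Choose three vertices of $\Delta$ and normalize $\tau^*$ to vanish on them. Let $\iota$ be twice the area of the triangle they span. Let $\Psi''$ be the Hessian of \eqref{eqn:Psi} in the remaining $r-n$ variables, with $\det\Psi''=1$ if $r=n$. This defines all the terms in \eqref{eqn:C}.

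\section{The Mirror Map}\label{sec:map}

\subsection{The inverse mirror map on a tube}
Let $\cH=\{\si|_{\cA}:\si\in\cS\}+\cK$. This is an open convex subset of $\cK$, stable under multiplication by $\lambda\geq1$. It contains $\lambda\tau^*$ for all $\lambda>1$.

\begin{proposition}\label{prop:tube}
Over the tube $\{\Re t\in\cH\}$, the map $\mu$ is biholomorphic.
\end{proposition}
\begin{proof}
Let $\tau\in\cH$. Extend its summand in $\cK$ by the lower convex hull. This gives $\si\in\cS$ with $\si|_{\cA}=\tau$, such that each $\partial\si(m)$ contains a ball. The function $\si$ can be chosen bounded locally uniformly in $\tau$. If $\si_P|_{\cA}=\tau$, then Lemma \ref{lm:compare} shows that $P\in\cU$ and $R_P(0)\leq-\min\si$. By Mahler's inequality and the continuity of $\si_P$, the map $\mu$ is proper over the tube. So it is a finite branched covering.

We compute the degree over $\Re t=\lambda\tau$, with $\lambda$ large. For any preimage $P$, each $E_m$ contains a ball of radius $c\lambda$, on which $R_P(u)=m\cdot u-\lambda\tau_m$. Apply Mahler's inequality on this ball. Over its center, each monomial with $m'\neq m$ is smaller than $e^{R_P}$ by a factor $O(e^{-c\lambda})$. Therefore
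\begin{equation}\label{eqn:deep}
a_m=\epsilon_me^{-t_m}(1+O(e^{-c\lambda})).
\end{equation}
In the coordinates $-\log(\epsilon_ma_m)$, on the unit polydisc about $t$, the map $\mu$ differs from the identity by $O(e^{-c\lambda})$. So the degree is one.
\end{proof}

\subsection{Extension to the boundary}
Let $\bK=\{\Re t=\tau^*\}$, a compact torus. We call a point of $\bK$ \emph{special} if it equals $\tau^*+\ii\theta$ for an affine function $\theta$.

\begin{proposition}\label{prop:boundary}
The inverse of $\mu$ extends holomorphically, with values in $\cU$, to a neighborhood of each non-special point $t\in\bK$.
\end{proposition}
\begin{proof}
Let $P_i\in\cU$ be any sequence with $\mu(P_i)\to t$ and $\Re\mu(P_i)=\lambda_i\tau^*$, where $\lambda_i\geq1$. As above, a subsequence converges to some $P$. It satisfies $\si_P\geq\si^*$ with equality on $\cA$. We claim that $P\in\cU$.

Suppose that a hole $E_j$ of $P$ is empty. Then $j\in J$ by Lemma \ref{lm:compare}, and $\MA(\si_P)\leq\pi^2$ on the connected set $\Omega\cup\{j\}$. We show by Hopf's argument that $\si_P=\si^*$. Otherwise there is a closed disc $\{|\xi-\xi_1|\leq a\}$ in this set which meets $\{\si_P=\si^*\}$ in a single boundary point $\xi_0$. Put $\mathfrak b=e^{-M|\xi-\xi_1|^2}-e^{-Ma^2}$. For large $M$ we have $\mathcal L\mathfrak b>0$ on a small closed disc about $\xi_0$. For small $\varepsilon>0$, the function $\si^*+\varepsilon\mathfrak b$ is convex on this disc, has Hessian determinant greater than $\pi^2$, and is strictly less than $\si_P$ on the boundary. By comparison it is strictly less than $\si_P$ at $\xi_0$, which is false.

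So $\si_P=\si^*$, and by Lemma \ref{lm:MA} a rotation of $P$ is Harnack. Two Harnack curves with the same amoeba share a real arc after a change of signs, and they are irreducible. Hence, after rotating the whole sequence, $P_i\to P^*$. Then $t_m=\tau^*_m$ for $m\notin J$. For $l\in J$, the tori $T_l$ of $P_i$ converge to the torus through $p_l$, on which $P^*$ vanishes only at $p_l$. The argument in \eqref{eqn:t} has uniformly bounded oscillation, because the degree of $P_i$ is bounded. By dominated convergence, the limit of $t_l(P_i)$ is the same for all sequences in $\cU$ tending to $P^*$. A sequence of Harnack polynomials shows that it is $\tau^*_l$. Thus $t$ is special, a contradiction. This proves the claim.

By the claim, $\mu^{-1}(t)$ is non-empty and compact, hence finite. So $\mu$ is a finite open map near each point of this fiber. Nearby points of the tube have only one preimage. Therefore the fiber is a single point, and the local degree there is one.
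\end{proof}

Let $\cD$ be the union of the tube with small balls about the non-special points of $\bK$. It is connected. We write $P(t)$ for the inverse of $\mu$ on $\cD$.

\subsection{Singular mirror curves}
For smooth $C_{P(t)}$, let $\mathsf A\subset H_1(C_{P(t)};\bQ)$ be the span of the $\alpha_{mm'}$. Deep in a K\"ahler cone, \eqref{eqn:deep} shows that the curve is glued from pairs of pants, one for each triangle. If $mm'$ is an edge of the triangulation, then $\alpha_{mm'}$ is the neck or puncture loop dual to it. These cycles span a subspace equal to its own annihilator under the intersection form. The smooth locus in $\cD$ is connected, so $\mathsf A=\mathsf A^\perp$ throughout it.

\begin{proposition}\label{prop:walls}
The set of $t\in\cD$ for which $C_{P(t)}$ is singular is locally a finite union of hyperplanes $\gamma\cdot t=c$, with $\gamma\in\bL\setminus\{0\}$ and $\Re c=0$.
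\end{proposition}
\begin{proof}
The discriminant is a hypersurface. At a generic point $P_0$ of it the curve has a single node $p$, and the tangent hyperplane is $\dot P(p)=0$ \cite[Chapter 1]{GKZ}. Let $T_p\subset T\setminus C_{P_0}$ be a small torus linking both branches. The integral of $(\dot P/P_0)\,d\log x\wedge d\log y$ over $T_p$ is a nonzero multiple of $\dot P(p)$. For nearby smooth curves, $T_p$ is the tube over the vanishing cycle $\nu$, so $\nu\neq0$.

The classes $\alpha_{mm'}$ have no monodromy around $P_0$. By the Picard-Lefschetz formula, $\nu\in\mathsf A^\perp=\mathsf A$. So $T_p$ is homologous to $\sum\gamma_mT_m$ with $\gamma$ rational, and $\gamma\cdot\dot t$ is a nonzero multiple of $\dot P(p)$ at $P_0$. Hence $\gamma\cdot t$ is locally constant on the discriminant. The discriminant is invariant under rotations, so $\gamma\in\bL\otimes\bQ$.

For the real part we use the regulator form of $(F_1,F_2,F_3)=(P,x,y)$, as in \cite{De}:
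$$
\sum_{\mathrm{cyclic}}\log|F_1|\Big(d\arg F_2\wedge d\arg F_3-\tfrac13\,d\log|F_2|\wedge d\log|F_3|\Big).
$$
Its differential is $-\Re(d\log F_1\wedge d\log F_2\wedge d\log F_3)$, which vanishes on the surface $T\setminus C_P$. Its integral over $T_m$ is $4\pi^2(R_P(u)-m\cdot u)=-4\pi^2\Re t_m$. At $P_0$ its integral over $T_p$ is zero, as one sees by shrinking $T_p$ to $p$. So $\Re(\gamma\cdot t)=0$ at $P_0$.
\end{proof}

\section{B-model Topological Strings}\label{sec:B}

\subsection{The Eynard-Orantin recursion}
Let $C_P$ be smooth, with $P=P(t)$. For an integer framing $f$ put
$$
\hat x=\log x+f\log y,\qquad \Phi=\ii\,\log y\ d\hat x .
$$
For all but finitely many $f$, the form $d\hat x$ has simple zeros and has a pole at each puncture. Let $p\mapsto\bar p$ be the local involution at a zero. Let $\omega_{0,2}=B$ be the fundamental bidifferential of $\overline{C}_P$ with vanishing periods on $\mathsf A$, and let $\omega_{0,1}=0$. The recursion of \cite{EO07} is
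\begin{multline}\label{eqn:EO}
\omega_{g,v+1}(p_0,\vec p\,)=\sum_{d\hat x(a)=0}\Res_{p\to a}
\frac{\int_{\bar p}^{p}B(p_0,\cdot)}{2(\Phi(p)-\Phi(\bar p))}
\Big(\omega_{g-1,v+2}(p,\bar p,\vec p\,)\\
+\sum_{g_1+g_2=g,\ I_1\sqcup I_2=\vec p}\omega_{g_1,|I_1|+1}(p,I_1)\,\omega_{g_2,|I_2|+1}(\bar p,I_2)\Big).
\end{multline}
For a form $e$ which is regular at the zeros of $d\hat x$, put $\langle e;\omega\rangle=\sum_a\Res_a(\omega\int e)$. Define $\langle e_1,\dots,e_v;\omega_{g,v}\rangle$ by applying this pairing in each variable. We need two known facts.

\medskip
\noindent\emph{Change of kernel} \cite{EO07,EMO}. Let $e_j$ be holomorphic forms, and add $\sum K_{jl}\,e_j\otimes e_l$ to $B$, with $K$ symmetric. The new value of $\langle e_{l_1},\dots,e_{l_v};\omega_{g,v}\rangle$ is a sum over connected stable graphs of genus $g$ with $v$ legs, each divided by its number of automorphisms. The vertices carry the old values of these pairings, and the edges carry $K$. This also follows from the graph sum of \cite{DOSS}, whose edge weights are linear in the regular part of $B$.

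\medskip
\noindent\emph{The Gaussian curve} \cite{EO07,IKT}. On $\bP^1$ take $\bar z=1/z$, $B=dz\,dz'/(z-z')^2$, and $\Phi(z)-\Phi(\bar z)=-\lambda(z-z^{-1})^2dz/z$. For $v\geq1$ and $2h-2+v>0$,
\begin{equation}\label{eqn:Gauss}
\langle dz/z,\dots,dz/z;\omega_{h,v}\rangle=f_h^{(v)}(\lambda),
\end{equation}
where, with $B_{2h}$ the Bernoulli numbers,
$$
f_0=\tfrac12\lambda^2\log\lambda-\tfrac14\lambda^2,\qquad f_1=-\tfrac1{12}\log\lambda,\qquad
f_h=\frac{B_{2h}}{2h(2h-2)}\lambda^{2-2h}\quad(h\geq2).
$$

\subsection{The Remodeling Theorem}
Fix $j_0\in J$ and put $\partial=-\partial/\partial t_{j_0}$. Derivatives of $\Phi$ are taken at fixed $\hat x$, so that $\dot\Phi=\pm\ii\varpi$. By \eqref{eqn:period}, the form $\partial\Phi$ has no residues at the punctures and has constant periods on $\mathsf A$. Define
$$
W_g(t)=\langle\partial\Phi,\partial\Phi,\partial\Phi;\omega_{g,3}\rangle .
$$

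\begin{theorem}[Eynard-Orantin \cite{EO15}, Fang-Liu-Zong \cite{FLZ}]\label{thm:BKMP}
Let $\tau$ lie in the K\"ahler cone of $X$, and let $f$ be generic. If $\Re t=\lambda\tau$ with $\lambda$ large, then for all $g\geq0$
$$
W_g(t)=\text{\rm constant}+\sum_{\gamma\neq0}\gamma_{j_0}^3\,\epsilon(\gamma)\,N_{g,\gamma}\,e^{-\gamma\cdot t}.
$$
\end{theorem}

This is the closed string sector of the conjecture of \cite{BKMP}, differentiated by the variational formula of \cite{EO07}. Expanding the logarithm in \eqref{eqn:t} gives the usual hypergeometric mirror map, with Novikov variables $\epsilon(\gamma)e^{-\gamma\cdot t}$. The factor $\ii$ in $\Phi$ absorbs the sign $(-1)^{g-1}$ in \cite{FLZ}. Sign conventions for the kernel vary in the literature. The one in \eqref{eqn:EO} matches the resolved conifold, whose genus $g$ potential has leading singularity $f_g(\ii t)$.

For each $f$, the function $W_g$ is holomorphic outside a proper analytic subset of $\cD$. By Theorem \ref{thm:BKMP} and analytic continuation it is independent of generic $f$. So $W_g$ is holomorphic at every $t\in\cD$ for which $C_{P(t)}$ is smooth.

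\subsection{The graph sum near a nodal curve}
Continue $t_j$ and $W_g$ from the Harnack locus near $P^*$ to small $s$ with $s_j\neq0$ and $|\arg s_j|<\pi$. By \eqref{eqn:tj}, the matrix
$$
L_{jl}=-\partial t_j/\partial s_l=\operatorname{diag}(\log(1/s_j))_{jl}+O(1)
$$
is invertible. Put $|s|=\max|s_j|$ and $s_{\min}=\min|s_j|$. The next lemma needs only the leading singular behavior, which goes back to the singular limits of \cite{EO07}.

\begin{lemma}\label{lm:graph}
The function $W_g$ is the sum over connected stable graphs of genus $g$ with three legs, with half edges labeled by $J$, and with the following weights. A leg carries $(L^{-1})_{lj_0}$ and an edge carries $(4\pi^2L)^{-1}$. A vertex of genus $h$ with labels $l_1,\dots,l_v$ carries
\begin{equation}\label{eqn:V}
(2\pi)^vf_h^{(v)}(2\pi s_{l_1})\cdot\one_{l_1=\dots=l_v}+O\big(|s|^{1/2}s_{\min}^{2-2h-v}\big).
\end{equation}
\end{lemma}
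\begin{proof}
Choose $f$ generic for the normalization of $C_{P^*}$, and such that $\hat x$ is a coordinate on both branches at each node. Let $e_j=\partial\Phi/\partial s_j$ at fixed $t'$, a holomorphic form. Fix a vertex $m_0$ of $\Delta$. Let $B^0$ be the fundamental bidifferential normalized on the cycles $\nu_j$, $j\in J$, and $\alpha_{mm_0}$, $m\notin J$. Away from the nodes, $B^0$ and $e_j$ depend holomorphically on $(t',s)$, including at $s=0$ \cite[Chapter III]{Fay}.

By Weierstrass preparation, near $p_j$ the curve has the form
$$
\log y=Y_0(\hat x)\pm Y_1(\hat x)\sqrt{(\hat x-\hat x_j)^2-4q_j},
$$
where $Y_1$ and $q_j/s_j$ are holomorphic units. Put $\hat x=\hat x_j+\sqrt{q_j}(z+z^{-1})$. This identifies the $j$th neck with an annulus whose radii are of order $|s_j|^{\pm1/2}$. The zeros of $d\hat x$ on it are $z=\pm1$. Replacing $z$ by $1/z$ if necessary, we have $\oint_{|z|=1}\Phi=4\pi^2\ii s_j$. On the cores $\frac12\leq|z|\leq2$ of the $j$th and $l$th necks,
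\begin{equation}\label{eqn:neck}
\begin{aligned}
\Phi(z)-\Phi(1/z)&=-2\pi s_j\,(1+O(|s|^{1/2}))\,(z-z^{-1})^2\,dz/z,\\
e_l(z)&=\one_{j=l}\,2\pi\,dz/z+O(|s|^{1/2}),\\
B^0(z,z')&=\one_{j=l}\,dz\,dz'/(z-z')^2+O(|s|^{1/2}).
\end{aligned}
\end{equation}
The first line follows from the local form. In the other two, the remainders are holomorphic on the annuli, have zero periods, and are bounded relative to $dz/z$ and $dz'/z'$ on circles near the ends. Cauchy's estimates for their Laurent coefficients give the stated bounds.

Orient $\alpha_{lm_0}$ to cross the $l$th neck in the direction of increasing $|z|$. Riemann's bilinear relations and \eqref{eqn:period} show that $L$ is symmetric, and that
$$
\int_{\alpha_{lm_0}}B^0=-\frac{e_l}{2\pi},\qquad \int_{\alpha_{lm_0}}e_j=2\pi L_{lj}.
$$
The signs can be read from \eqref{eqn:neck}. The $e_j$ have no periods on $\alpha_{mm_0}$ for $m\notin J$. Therefore
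$$
B=B^0+\sum_{j,l}\big((4\pi^2L)^{-1}\big)_{jl}\,e_j\otimes e_l,\qquad
\partial\Phi=\sum_l(L^{-1})_{lj_0}e_l .
$$
The change of kernel formula gives the graph sum, with vertices $\langle e_{l_1},\dots,e_{l_v};\omega^0_{h,v}\rangle$ computed from $B^0$.

Such a vertex is a finite sum of iterated contour integrals, each containing $2h-2+v$ recursion kernels. The contours are fixed circles about the points $z=\pm1$ and about the other zeros of $d\hat x$. A kernel is $O(1/|s_j|)$ on the $j$th neck and $O(1)$ at the other zeros. By \eqref{eqn:neck}, a term lies within the error of \eqref{eqn:V} unless all its kernels are on one neck $j$ and all $l_i=j$. Within the same error, the remaining terms add up to the Gaussian pairing \eqref{eqn:Gauss} at $\lambda=2\pi s_j$, multiplied by $(2\pi)^v$.
\end{proof}

\section{All Genus Asymptotics}\label{sec:asym}

In this section we set $t_m=0$ at the three chosen vertices, so that $t$ has $r$ free coordinates. The torus $\bK$ then has $\iota$ special points. They are permuted by translations which preserve $W_g$ and $e^{\beta\cdot t}$. We write $\theta=\Im t$ and $\theta'=\Im t'$.

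\subsection{Coordinates at the corner}
Put $\delta_j=\varphi_j(t',0)-t_j$. Then
\begin{equation}\label{eqn:phase}
\beta\cdot t=\Psi(t')+\sum_{j\in J}d_j\delta_j .
\end{equation}
Let $c=(c_{jl})$ be the matrix $-\partial\varphi_j/\partial s_l$ at $P^*$, plus $c_*$ times the identity. By Lemma \ref{lm:local}(c) it is symmetric, with $c_{jl}=2G(p_j,p_l)$ for $j\neq l$. Choose the constant $c_*$ so that all entries are positive. Put $\zeta_j=s_j(\log(1/s_j)-c_*)$. When $\Re t'=t'(P^*)$, equation \eqref{eqn:tj} reads
\begin{equation}\label{eqn:delta}
\delta_j=\zeta_j+\sum_lc_{jl}s_l+O\big(|s|(|s|+|\theta'|)\big).
\end{equation}
On a small sector $|\arg\zeta_j|<5\pi/6$, the variable $s_j$ is a holomorphic function of $\zeta_j$, and $ds_j/d\zeta_j\to0$ at the origin. So the Jacobian of $\zeta\mapsto\delta$ is close to the identity. Let $\one_J$ be the indicator function of $J$.

\begin{lemma}\label{lm:half}
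Let $t=\tau^*-\rho\one_J+\ii\theta$, with $\rho\geq0$ and $\theta$ small and not both zero. Then $P(t)$ is the polynomial with coordinates $(t',s(\zeta))$ for a small $\zeta$ with all $\Re\zeta_j>0$. In particular $C_{P(t)}$ is smooth. If $\rho>0$, then $\Re t\in\cH$.
\end{lemma}
\begin{proof}
Write \eqref{eqn:delta} as $\delta=\zeta+\mathsf g(\zeta)$. Let $\zeta^+$ be the nearest point to $\zeta$ with all real parts non-negative. The equation $\delta=\zeta+\mathsf g(\zeta^+)$ has a unique small solution, by the contraction principle. Let $s$ correspond to $\zeta^+$. Put $a_l=\arg s_l$ and $\ell_l=\log(1/|s_l|)-c_*$. Then $|a_l|\leq2\pi/3$ and
$$
\Re\zeta_l^+=\ell_l\Re s_l+|s_l|\,a_l\sin a_l .
$$
Let $Z=\max\Re\zeta_l^+$ and $Y=\sum|s_l|/\ell_l$. If $|a_l|\leq\pi/4$, then $|s_l|\leq Z$. Otherwise $a_l\sin a_l$ is bounded below by a positive constant. Since all $c_{jl}>0$, it follows that $-\Re\sum_lc_{jl}s_l$ is comparable to $Y$, up to an error $o(Z)$.

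By Lemma \ref{lm:local}(d), $\Re\delta_j$ is comparable to $\rho+|\theta'|^2$. The remainder in \eqref{eqn:delta} is $o(Y+|\theta'|^2)$. Hence each $\Re\zeta_j$ is comparable to $\rho+|\theta'|^2+Y$, up to an error $o(Z)$. Taking the maximum over $j$ shows that this error can be absorbed. So $\zeta=\zeta^+$, and all $\Re\zeta_j$ are positive unless $\rho$, $\theta'$ and $s$ all vanish. In that case $\theta=0$ as well.

Let $\rho>0$. For $\theta=0$ the solution has all $s_j>0$, and the same holds for nearby real $t$. So all real points near $\tau^*-\rho\one_J$ are restrictions of functions in $\cS$. Subtracting a small element of $\cK$ shows that $\tau^*-\rho\one_J\in\cH$. Near this point the polynomial we have found lies in $\cU$, so it equals $P(t)$. The equality extends to all small $\theta$ by analytic continuation, and to $\rho=0$ by continuity.
\end{proof}

\subsection{The model graph sum}
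For $\sy\in(\bC\setminus\bR_{\leq0})^J$ put
$$
\sff_0(\sy)=\sum_jf_0(\sy_j)-\frac12\sum_{j,l}c_{jl}\sy_j\sy_l,\qquad
\sff_h(\sy)=\sum_jf_h(\sy_j)\quad(h\geq1).
$$
Let $\eta$ be a parameter and $M=1-\eta\,\sff_0''(\sy)$. Let $\cW_g(\sy;\eta)$ be the sum over the graphs of Lemma \ref{lm:graph}, with legs $(M^{-1})_{lj_0}$, edges $\eta M^{-1}$, and vertices $\partial_{l_1}\cdots\partial_{l_v}\sff_h(\sy)$. Introduce $\sz$ and $\sx$ by
\begin{equation}\label{eqn:xyz}
\sz_j=\sy_j-\eta\,\sy_j\log\sy_j,\qquad \sx=\sy-\eta\nabla\sff_0(\sy)=\sz+\eta\,c\,\sy .
\end{equation}
Let $\cC=\{1-|a|+\ii a:a\in\bR\}$, oriented upwards.

\begin{proposition}\label{prop:tree}
Expand the form $\cW_g\,e^{d\cdot\sx}d\sx$ in powers of $\eta$ at fixed $\sz$, and integrate termwise. Then
$$
\frac{1}{(2\pi\ii)^n}\int_{\sz\in\cC^n}\cW_g\,e^{d\cdot\sx}d\sx
=\beta_{j_0}^3\,(-1)^{g-1}(2\pi)^{2g}\,\frac{b_g(\beta)\,\cT}{\prod_jd_j^3}\ \eta^{2n-2}+O(\eta^{2n-1}).
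$$
\end{proposition}
\begin{proof}
Define formal series $\cF_g(\sx;\eta)$ by the heat flow
$$
\exp\sum_gw^{2g-2}\cF_g=\exp\Big(\frac{\eta w^2}{2}\sum_j\frac{\partial^2}{\partial\sx_j^2}\Big)\exp\sum_hw^{2h-2}\sff_h(\sx).
$$
By Wick's formula, $\cF_g$ is a sum over all connected graphs of genus $g$. Each edge has a label in $J$ and weight $\eta$, and the vertices carry derivatives of $\sff_h(\sx)$. In $\partial_{j_0}^3\cF_g$, sum first over the genus zero vertices of valence one and two. The trees of genus zero attached to a vertex move its argument to the solution of $\sy=\sx+\eta\nabla\sff_0(\sy)$. The chains of bivalent vertices add up to $M^{-1}$. Hence $\cW_g=\partial_{j_0}^3\cF_g(\sx;\eta)$.

The substitution $\sx=\sz+O(\eta)$ changes a holomorphic $n$-form by an exact form at each order. All terms decay exponentially along $\cC^n$. So we may integrate over $\sx\in\cC^n$ instead. Integration by parts then replaces each $\partial_j$ by $-d_j=\beta_j$. It remains to integrate $\cF_g\,e^{d\cdot\sx}$.

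Split each vertex into the \emph{pure} vertices $f_h(\sx_j)$, of color $j$, and the quadratic vertex. If a graph has no pure vertex of some color $j$, its weight is polynomial in $\sx_j$ and its integral is zero. Quadratic vertices have valence at most two. So a contributing graph contains at least $n-1$ chains joining pure vertices of different colors, and each such chain has at least two edges. The graph therefore has at least $2n-2$ edges. Equality holds exactly for trees on $J$ with one quadratic vertex inserted in each edge. Such a subdivided edge acts as $-\eta^2w^2c_{jl}\partial_j\partial_l$, and so contributes $-\eta^2w^2c_{jl}d_jd_l$.

Hankel's formula gives, for every $h\geq0$ and $d>0$,
$$
\frac{1}{2\pi\ii}\int_{\cC}f_h(\sx)e^{d\sx}d\sx=\frac{(2h-1)B_{2h}}{(2h)!}\,d^{2h-3}.
$$
Multiplied by $w^{2h-2}$ and summed over $h$, this is $-1/(4d\sinh^2(dw/2))$. So the leading term of the integral of $\sum_g w^{2g-2}\cF_g\,e^{d\cdot\sx}$ is
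$$
(-\eta^2w^2)^{n-1}\,\cT\prod_j\frac{-1}{4d_j\sinh^2(d_jw/2)}
=-\frac{\eta^{2n-2}\,\cT}{w^2\prod_jd_j^3}\prod_j\Big(\frac{d_jw/2}{\sinh(d_jw/2)}\Big)^2.
$$
By \eqref{eqn:S}, the coefficient of $w^{2g}$ in the last product is $(-1)^g(2\pi)^{2g}b_g(\beta)$.
\end{proof}

\subsection{The main theorem}

\begin{theorem}[all genus asymptotics along a ray]\label{thm:main}
For every admissible $\beta$ and every $g\geq0$, formula \eqref{eqn:main} holds, with $C(\beta)$ given by \eqref{eqn:C}.
\end{theorem}
\begin{proof}
\emph{Step 1: the Fourier integral.}
Fix small balls $V_0\Subset V_1\Subset V$ about $\theta=0$, such that Lemma \ref{lm:half} applies on $\overline V$. We make the same construction at all $\iota$ special points and suppress the others from the notation. Choose $0<\rho\ll\kappa\ll1$. Then choose $\tau_1\in\cH$ very close to $\tau^*-\rho\one_J$, with $\gamma\cdot\tau_1\neq0$ for all $\gamma\in\bL\setminus\{0\}$.

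The point $\tau_1$ lies in the K\"ahler cone of some triangulation. By Propositions \ref{prop:tube} and \ref{prop:walls}, $W_g$ is holomorphic over the whole ray $\Re t=\lambda\tau_1$, $\lambda\geq1$. Theorems \ref{thm:BKMP} and \ref{thm:flop} give
\begin{equation}\label{eqn:Fourier}
(k\beta_{j_0})^3\,\epsilon(\beta)^kN_{g,k\beta}=\frac{1}{(2\pi\ii)^r}\int_{\Re t=\tau_1}W_g(t)\,e^{k\beta\cdot t}\,dt .
\end{equation}

\emph{Step 2: localization.}
Let $\chi(\theta)$ and $\psi(\theta)$ be smooth functions with values in $[0,1]$. We take $\chi=1$ on $V_1$ and $\chi=0$ outside $V$. We take $\psi=0$ near $0$ and $\psi=1$ outside $V_0$. Deform $\Re t$ linearly from $\tau_1$ to
$$
\chi\,\big(\tau^*+(\kappa\psi-\rho)\one_J\big)+(1-\chi)(\tau_1-\kappa\tau^*).
$$
The deformation meets no singularity of $W_g$. There are three regions to check.
\begin{itemize}
\item For $\theta\notin V$ we stay in $\cD$, by Proposition \ref{prop:boundary}. Since $\kappa$ is small, only the singular hyperplanes which meet $\bK$ matter. They have $\gamma\cdot\tau^*=0$ by Proposition \ref{prop:walls}. So $\Re(\gamma\cdot t)=\gamma\cdot\tau_1\neq0$ throughout.
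\item For $\theta\in\overline V\cap\operatorname{supp}\psi$ we stay close to a compact part of $\bK$ on which the curves are smooth, by Lemma \ref{lm:half}.
\item Where $\psi=0$ we stay arbitrarily close to $\Re t=\tau^*-\rho\one_J$, and Lemma \ref{lm:half} applies again.
\end{itemize}
On the new contour $\Re(\beta\cdot t)<S$ for $\theta\notin V_0$, because $\beta\cdot\one_J<0$, $\beta\cdot\tau^*>0$ and $\rho\ll\kappa$. So the part outside $V_1$ is exponentially smaller than $e^{kS}$. Over $\overline V_1$ we have $\Re t'=t'(P^*)$. There all $\Re\zeta_j>0$, by Lemma \ref{lm:half} and continuity.

\emph{Step 3: Hankel contours.}
Let $k$ be so large that all $\Re\zeta_j>1/k$ over $\overline V_1$. Keeping $t'$ and $\Im\zeta$ fixed, decrease each $\Re\zeta_j$ until $k\zeta_j\in\cC$. During this deformation $|\arg\zeta_j|\leq3\pi/4$ and $|\zeta_j|\geq1/2k$. So $W_g$ is holomorphic and bounded by a power of $k$, by Lemma \ref{lm:graph}. By \eqref{eqn:phase}, the derivative of $\beta\cdot t$ in $\zeta_j$ is close to $d_j$. Hence $\Re(\beta\cdot t)$ decreases, and the chain swept out by $\partial V_1$ is exponentially negligible.

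The resulting chain lies in the manifold $\{\Re t'=t'(P^*),\ k\zeta\in\cC^n\}$. It covers a fixed neighborhood of $\theta'=\Im\zeta=0$ with degree one. Indeed, on $\partial V_1$ the map $\theta\mapsto(\theta',\Im\zeta)$ is close to the linear isomorphism $\theta\mapsto(\theta',(\nabla_{t'}\varphi_j\cdot\theta'-\theta_j)_j)$. On this manifold, \eqref{eqn:phase} gives
$$
k\Re(\beta\cdot t)\leq kS-c'k|\theta'|^2-c'k|\zeta|+O(1),\qquad c'>0 .
$$
Let $\ell$ be the large solution of $\ell=\log(k\ell)-c_*$, so that $\ell=\log k+O(\log\log k)$. Up to an error smaller than $e^{kS}$ times any power of $k$, we may restrict the integral to
\begin{equation}\label{eqn:region}
|\theta'|\leq\ell/\sqrt k,\qquad |k\zeta|\leq\ell^2 .
\end{equation}

\emph{Step 4: identification of the graph sums.}
Put $\eta=1/\ell$, $\sy=k\ell s$ and $\sz=k\zeta$. These satisfy the first equation of \eqref{eqn:xyz} exactly. Define $\sx$ by the second. On the region \eqref{eqn:region}, equations \eqref{eqn:tj}, \eqref{eqn:phase} and \eqref{eqn:delta} give
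\begin{gather*}
L=\ell\,(M+O(k^{-1/3})),\qquad k^n\,d\delta=(1+O(k^{-1/3}))\,d\sx,\\
k\beta\cdot t=kS-\tfrac k2\Psi''(\theta',\theta')+d\cdot\sx+O(k^{-1/3}).
\end{gather*}
We now compare the weights of Lemma \ref{lm:graph} with those of $\cW_g$. A vertex has the extra factor $(k\ell/2\pi)^{2h-2}(k\ell)^v$. Distribute $(k\ell)^v$ over its half edges. Then an edge has the extra factor $(k\ell/2\pi)^2$, and a leg has the extra factor $k$. Therefore
$$
W_g=k^3\Big(\frac{k\ell}{2\pi}\Big)^{2g-2}\big(\cW_g(\sy;\eta)+O(k^{-1/3})\big).
$$

For fixed $\sz\in\cC^n$, the function $\cW_g\,e^{d\cdot\sx}\det(\partial\sx/\partial\sz)$ is holomorphic in $\eta$ on the disc $|\eta|\leq c''/\log(2+|\sz|)$. It is $O(e^{-c''|\sz|})$ there, if the constant $c''>0$ is small. On \eqref{eqn:region}, the value $\eta=1/\ell$ lies in half of this disc. By Cauchy's estimates, the Taylor remainder after order $2n-2$ has integral $O(\eta^{2n-1})$. So the expansion of Proposition \ref{prop:tree} applies to the actual integral. The integral over $\theta'$ is Gaussian. Adding the $\iota$ special points, we find that \eqref{eqn:Fourier} equals
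$$
\frac{\iota\,e^{kS}\,k^{3-n}}{\sqrt{k^{r-n}\det(2\pi\Psi'')}}\Big(\frac{k\ell}{2\pi}\Big)^{2g-2}
\beta_{j_0}^3(-1)^{g-1}(2\pi)^{2g}\frac{b_g(\beta)\,\cT}{\prod_jd_j^3}\ \ell^{2-2n}\,(1+O(1/\ell)).
$$
Here we used $\cT>0$ and $b_g(\beta)>0$ to write the error as a relative one. Dividing by $(k\beta_{j_0})^3$ and replacing $\ell$ by $\log k$ gives \eqref{eqn:main}.
\end{proof}

\subsection{Gopakumar-Vafa invariants and examples}
The Gopakumar-Vafa invariants $n_{g,\gamma}$ are defined by
$$
\sum_{g,\gamma}N_{g,\gamma}w^{2g-2}Q^\gamma=\sum_{g,\gamma}\sum_{a\geq1}\frac{n_{g,\gamma}}{a}\Big(2\sin\frac{aw}{2}\Big)^{2g-2}Q^{a\gamma}.
$$

\begin{corollary}\label{cor:GV}
Formula \eqref{eqn:main} also holds for $n_{g,k\beta}$. In particular,
$$
n_{g,k\beta}/n_{0,k\beta}\sim(-1)^g\,b_g(\beta)\,(k\log k)^{2g}.
$$
\end{corollary}
\begin{proof}
By M\"obius inversion, $n_{g,k\beta}-N_{g,k\beta}$ is a combination of the $N_{h,k\beta/a}$ with $h\leq g$ and $(h,a)\neq(g,1)$. The coefficients are $O(a^{2g})$. Apply Theorem \ref{thm:main} to the primitive class on the ray. The terms with $a\geq2$ are exponentially smaller than $N_{g,k\beta}$, since $S>0$. Those with $a=1$ are smaller by a factor $O(k^{-2})$.
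\end{proof}

Suppose that $\Delta$ is a triangle with three boundary lattice points, and that $\beta$ is negative on all compact divisors. Then $r=n$, and the Harnack curve is the image of a line under an isogeny of tori. Let $\vartheta_1,\vartheta_2,\vartheta_3$ be $\pi$ times the barycentric coordinates of $\xi\in\Delta$. Let $\Lambda$ be the Lobachevsky function. The classical formula for the line (see \cite{KO}) gives
$$
\si^*(\xi)=-\frac{\iota}{\pi}\big(\Lambda(\vartheta_1)+\Lambda(\vartheta_2)+\Lambda(\vartheta_3)\big).
$$
The surface $\Sigma$ is the upper half plane. The point $\xi$ corresponds to the apex of the triangle with base $[0,1]$ and angles $\vartheta_i$.

\begin{example}
Let $X$ be local $\bP^2$ and let $\beta$ be the class of a line. Then $n=1$ and $d=\iota=3$. We get $S=27\Lambda(\pi/3)/\pi=2.9075\ldots$ and $C(\beta)=4\pi^2/9$. This is the form \eqref{eqn:BCOV} predicted in \cite{KZ}.
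\end{example}

\begin{example}
Let $X$ be the crepant resolution of $\bC^3/\bZ_5$, with weights $(1,1,3)$. Its compact divisors $\bP^2$ and $\mathbb F_3$ have barycentric coordinates $\frac15(2,2,1)$ and $\frac15(1,1,3)$. Let $\beta$ have degrees $-d_1<0$ and $-d_2<0$ on them. The nodes are
$$
p_1=\tfrac12+\tfrac{\ii}{2}\tan\tfrac{2\pi}{5},\qquad p_2=\tfrac12+\tfrac{\ii}{2}\tan\tfrac{\pi}{5},
$$
so $G(p_1,p_2)=\log\frac{1+\sqrt5}{2}$. Hence
$$
N_{0,k\beta}\sim-\epsilon(\beta)^k\,\frac{40\pi^2\log\frac{1+\sqrt5}{2}}{d_1^2d_2^2}\cdot\frac{e^{kS}}{k^4(\log k)^4},
$$
where
$$
S=\frac{5d_1}{\pi}\Big(2\Lambda\big(\tfrac{2\pi}{5}\big)+\Lambda\big(\tfrac{\pi}{5}\big)\Big)
+\frac{5d_2}{\pi}\Big(2\Lambda\big(\tfrac{\pi}{5}\big)+\Lambda\big(\tfrac{3\pi}{5}\big)\Big).
$$
\end{example}

\end{document}
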